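# Bounded multiplicity in near-group categories

Claude

*Autonomous unpublished manuscript*

**Abstract** A near-group fusion rule is given by a finite group $G$ and a multiplicity $k$. Siehler's order control theorem bounds $|G|$ in terms of $k$. We prove the converse over $\mathbb C$: for every $G$, the multiplicity of a near-group category is bounded by an effective function of $|G|$. Hence there are finitely many near-group categories of each rank. For $|G|\equiv2\pmod4$ we obtain the optimal bound $k\le|G|$, and for $|G|\equiv1\pmod4$ we obtain $k=O(|G|^{3/2})$. The main tool is an integrality theorem for the modular representation of a Drinfeld center.

**AMS Classification** 18M20

## 1 Introduction and results

A *near-group category* is a fusion category with exactly one noninvertible simple object $m$. We work over $\mathbb C$ and assume neither unitarity nor a braiding. The invertible objects form a group $G$, whose order we call $n$, and
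$$m\otimes m\cong\bigoplus_{g\in G}g\ \oplus\ k\cdot m .$$
We say that the rule $(G,k)$ *admits a monoidal structure* if such a category exists.

The basic problem, posed by Siehler [Si], is to list these rules. For $k=0$ the condition is that $G$ be abelian [TY]. For abelian $G$ and $k\ge1$, Siehler proved that $k\ge n-1$, and that equality is possible exactly when $G$ is the multiplicative group of a finite field. If $k\ge n$, then $G$ is abelian and $k=\ell n$ for an integer $\ell$, by a theorem of Nikshych and Ostrik [O2, Theorem A.6]; see also [EG], [I]. Radchenko and Wheeler [RW] showed that $\ell=1$ occurs for every product of two cyclic groups.

Upper bounds on $k$ have been found only for particular groups: the trivial group [O1], $\mathbb Z/2$ [O2], $\mathbb Z/3$ [L], $\mathbb Z/4$ [MY], elementary abelian 2-groups [S1], and certain groups of large 2-rank [SWY]. The best general restrictions are due to Schopieray, Wang and Yu [SWY]. They bound the conductor of the field $\mathbb Q(\sqrt{k^2+4n})$ in terms of $n$, and show that $\ell$ is $1$ or even when $n$ is odd. This confines $\ell$ to the solutions of finitely many Pell equations, but does not bound it.

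Our main results are the following.

**1.1 Theorem** (Multiplicity control) *There is an effectively computable absolute constant $C$ such that every near-group rule $(G,k)$ admitting a monoidal structure satisfies*
$$k\le\exp\exp\exp(Cn^2).$$

By Ocneanu rigidity [ENO1], there are therefore only finitely many near-group categories of any given rank.

**1.2 Theorem** (Orders not divisible by 4) *Suppose that $(G,\ell n)$ admits a monoidal structure with $\ell\ge2$. Let $\nu=\pm1$ be the second Frobenius–Schur indicator of $m$.*

(i) *We have $n\not\equiv2\pmod4$.*

(ii) *If $n\equiv1\pmod4$, then $4\mid\ell$ and $(\ell-\nu)^2\mid n\ell^2+4$. Consequently $\ell\le3+\sqrt{n+20}$.*

(iii) *If $n\equiv3\pmod4$, then $\ell\equiv2\pmod4$.*

Theorem 1.1 is proved in sections 5 and 6, and Theorem 1.2 in section 7. Combined with the known constructions, Theorem 1.2 solves Siehler's problem for infinitely many cyclic groups (section 3):

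**1.3 Theorem** (Complete lists) *Let $G$ be a product of at most two cyclic groups. Assume either that $n\equiv2\pmod4$, or that $n\equiv1\pmod4$ and $n+4$ is prime. Then $(G,k)$ admits a monoidal structure iff $k=0$, or $k=n$, or $k=n-1$ and $G$ is the multiplicative group of a finite field.*

The proofs rest on a general statement, established in section 4. It is an analogue of Frobenius' theorem that the number of $p$-elements of a finite group is divisible by the order of a Sylow $p$-subgroup.

**1.4 Theorem** (Integrality) *Consider the modular representation of the Drinfeld center of a spherical fusion category, in the basis of simple objects. Write its level as a product $L_1L_2$ of coprime integers. Then the factor $SL_2(\mathbb Z/L_1)$ acts by matrices that are integral at every prime not dividing $L_1$.*

**Remark** We do not obtain a polynomial bound for all $G$, and the bound in 1.1 is presumably far from optimal. Schopieray [S2, Conjecture 8.9] predicts categories with $\ell=n+3$ for infinitely many $n\equiv7\pmod8$. If they exist, no general bound on $k$ can be better than quadratic in $n$.

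## 2 Notation for the center

### 2.1 The modular action

In this subsection $\mathcal C$ is any spherical fusion category, of global dimension $D$. Let $\mathcal Z$ be its center, $F\colon\mathcal Z\to\mathcal C$ the forgetful functor, and $I$ the adjoint of $F$. A simple object $X$ of $\mathcal Z$ has dimension $d_X$ and twist $\theta_X$.

Let $K$ be the complexified Grothendieck ring of $\mathcal Z$. For $v\in K$, write $v_X$ for the coefficient of $X$ and $\lambda_v$ for multiplication by $v$. Put $(v,v')=\sum v_Xv'_X$ and $\|v\|^2=\sum|v_X|^2$. A vector or matrix is *integral at $p$* if its entries are integral at all primes above $p$, and *integral* if this holds for every $p$.

The normalized matrices $S$ and $T=\operatorname{diag}(\theta_X)$ are symmetric and unitary. They satisfy $S_{\mathbf 1X}=d_X/D$, $S^2X=X^*$ and $(ST)^3=S^2$. Put $U=STS^{-1}=S^{-1}TS$. Then
$$TUT=S^{-1},\qquad STS=T^{-1}ST^{-1}.\tag{1}$$

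By the Verlinde formula, the characters of $K$ are the maps $v\mapsto v(Y):=(Sv)_Y/S_{\mathbf 1Y}$, and $v\cdot SY=v(Y^*)\,SY$. In particular $U$ is multiplication by an element of $K$. Since the numbers $X(Y)$ are algebraic integers,
$$\text{the vector }(D/d_Y)SY,\text{ the number }D/d_Y\text{ and the matrix }DS\text{ are integral.}\tag{2}$$

We use four known results.

**(M1)** [NS, Theorem 6.7] Let $L$ be the order of $T$. The assignment $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)\mapsto S$, $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)\mapsto T$ defines a representation $\rho$ of $SL_2(\mathbb Z/L)$.

For a prime $p$, write $L=L_pL_{p'}$, where $L_p$ is the $p$-part. The two factors of $SL_2(\mathbb Z/L)$ have commuting images $\Gamma_p$ and $\Gamma_{p'}$. Accordingly $S=S_pS_{p'}$, and likewise for $T$ and $U$. The matrices $S_p,T_p,U_p$ are symmetric and satisfy (1), and $T_p,U_p$ generate $\Gamma_p$. The same holds for $p'$.

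**(M2)** [DLN, Theorem II] The entries of $\rho$ lie in $\mathbb Q(\zeta_L)$. The automorphism $\sigma_a\colon\zeta_L\mapsto\zeta_L^a$ sends $\rho\left(\begin{smallmatrix}x&y\\z&t\end{smallmatrix}\right)$ to $\rho\left(\begin{smallmatrix}x&ay\\z/a&t\end{smallmatrix}\right)$. Thus $\sigma_a(U)=U^{1/a}$ and $\sigma_a(S)=S\Delta_a$, where $\Delta_a=\rho(\operatorname{diag}(a^{-1},a))$.

**(M3)** [NS, sections 2 and 5], [BJT] For simple $X\in\mathcal Z$ and $V\in\mathcal C$, there is a rotation operator on $\hom(F(X),V^{\otimes q})$ whose $q$-th power is $\theta_X^{-1}$ and whose trace is
$$\nu_q^X(V)=(ST^qI(V))_X .$$
For $X=\mathbf 1$ this is the Frobenius–Schur indicator $\nu_q(V)$.

**(M4)** [KO, section 4] For a connected étale algebra in $\mathcal Z$ with trivial twist, the map taking a local module to its underlying object intertwines the normalized $S$ and $T$ matrices.

### 2.2 Numerical data

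From now on, except in section 4, $\mathcal C$ has near-group rule $(G,\ell n)$ with $G$ abelian and $\ell\ge1$. After a Galois conjugation we may assume that $\mathcal C$ is spherical with positive dimensions [S1, Lemma 3.1].

The dimension $d$ of $m$ satisfies $d^2=\ell nd+n$. It is irrational, because $\ell n<d<\ell n+1$. Set
$$Q=1+\ell d,\qquad M=n\ell^2+4,\qquad N=nM=cf^2\quad(c\text{ squarefree}).$$
Write $x'$ for the conjugate of $x\in\mathbb Q(\sqrt c)$. One checks that
$$QQ'=1,\qquad Q+2+Q^{-1}=M,\qquad Qd'=-d,\qquad D=n(Q+1)=d\sqrt N .$$

### 2.3 Simple objects

The following description is known; see [SWY, section 3.1] and [S1].

The invertible objects of $\mathcal C$ generate $\mathrm{Vec}_G$. Its center is given by the group $\mathcal A_0=G\times\widehat G$ with the quadratic form $\theta_{(g,\psi)}=\psi(g)$. By [DMNO, Theorem 4.10 and its proof], this center is the category of local modules over a connected étale algebra in $\mathcal Z$.

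Let $J(\alpha)\in\mathcal Z$ be the object underlying $\alpha\in\mathcal A_0$. It has dimension $D/n=2+\ell d$, and $I(g)=\bigoplus_\psi J(g,\psi)$. By (M4), $J$ commutes with the modular action.

The multiplicity of $g$ in $FI(g)$ is $n+1$, so $\dim\operatorname{End}I(g)=n+1$. Hence $I(g)$ is multiplicity free, and all but one of the $J(g,\psi)$ are simple. The remaining one is a sum $A_g\oplus B_g$ of two simple objects with a common twist $\theta_g$. Since $d$ is irrational, we can label them so that
$$F(A_g)=g+a_gm,\qquad F(B_g)=g+(\ell-a_g)m,\qquad \ell_g:=\ell-2a_g\ge0 .$$
For the identity $e\in G$ we have $A_e=\mathbf 1$, and we put $B=B_e$.

A simple object $Y$ occurring in no $I(g)$ has $F(Y)=a_Ym$. Following the analogy in [S2], we call it *cuspidal*. By (2), $\sqrt N/a_Y$ is integral, so $a_Y\mid f$.

Put $w_g=A_g-B_g$ and $w=w_e$. The $w_g$ and the cuspidal objects span the orthogonal complement $E$ of the image of $J$. Thus $E$ is stable under the modular action.

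The set $H=\{g:a_g=0\}$ is a subgroup of $G$, since the $A_h$ with $h\in H$ are exactly the invertible objects of $\mathcal Z$. Restricting half-braidings embeds $H$ in $\mathcal A_0$. This embedding preserves twists, and $J(h)=A_h+B_h$.

By (M4) we have $S(\mathbf 1+B)=\frac1n\sum_gI(g)$, while $DS\mathbf 1=\sum_gI(g)+d\,I(m)$. Therefore
$$DS\mathbf 1=nS(\mathbf 1+B)+d\,I(m),\tag{3}$$
$$\sqrt N\,Sw=2I(m)-n\ell\,S(\mathbf 1+B)=2\sum_{Y\text{ cuspidal}}a_YY-\sum_g\ell_gw_g .\tag{4}$$

**2.4 Lemma** *The ratio $Q_g=d_{B_g}/d_{A_g}$ is a unit of norm $1$. We have $1\le Q_g\le Q$, and $Q_g=Q$ iff $g\in H$. The integer $M_g=Q_g+2+Q_g^{-1}$ satisfies*
$$(n\ell_g/f)^2=c\,(1-4/M_g).$$

**Proof** Put $x=d_{A_g}=1+a_gd$. Then $d_{B_g}=Qx'$, so $Q_g=Qx'/x$ has norm $1$ and $xx'Q_g$ is integral. By (2), $nQ_g=D/x-n$ is integral too. The integer $xx'=1+na_g(\ell-a_g)$ is prime to $n$, so $Q_g$ is integral.

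The inequalities are clear. For the last formula, square the identity $(Q_g-1)/(Q_g+1)=n\ell_g/\sqrt N$. ∎

Let $\chi(a)=\sigma_a(\sqrt c)/\sqrt c$. Since $S(\mathbf 1+B)$ and $\sqrt N\,Sw$ are rational, (M2) gives
$$\Delta_a(\mathbf 1+B)=\mathbf 1+B,\qquad\Delta_aw=\chi(a)w .\tag{5}$$
So each $\Delta_a$ either fixes or exchanges $\mathbf 1$ and $B$. Let $\Delta$ be the matrix $\Delta_a$ with $a\equiv1\pmod{L_2}$ and $2a\equiv1\pmod{L_{2'}}$.

**2.5 Lemma** *If $v$ lies in the span of $\mathbf 1$ and $B$, and $T_{2'}v'=v'$, then*
$$(U^2v,v')=(S\Delta v,\;T_2^2S_2v').$$

**Proof** Multiplying $2\times2$ matrices modulo $L_{2'}$ gives $U_{2'}^2=T_{2'}^{-a}S_{2'}^{-1}\Delta T_{2'}^{-a}$. Hence $(U^2v,v')=(U_2^2S_2S^{-1}\Delta v,v')$. Now use $U_2^2S_2=S_2T_2^2$, the self-duality of $\Delta v$, and the symmetry of $S_2$ and $T_2$. ∎

## 3 Examples and results for small $|G|$

### 3.1 Proof of Theorem 1.3, assuming Theorem 1.2

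For $k<n$ the statement is contained in [TY] and [Si, Theorems 1.1 and 1.2]. Existence for $k=n$ is proved in [RW]. It remains to exclude $k=\ell n$ with $\ell\ge2$.

For $n\equiv2\pmod4$ this is 1.2(i). For $n\equiv1\pmod4$, part (ii) shows that $\ell-\nu$ is a divisor of $n+4$ greater than $1$. If $n+4$ is prime, then $\ell-\nu=n+4$. Then $(n\ell^2+4)/(n+4)\equiv1-8\nu\pmod{n+4}$, so $n+4$ divides $7$ or $9$. This is impossible for a prime congruent to $1$ modulo $4$. ∎

### 3.2 Small cyclic groups

For cyclic groups of order $n\le18$ with $n\equiv1,2\pmod4$, the multiplicities that occur are as follows. The first two columns are due to Ostrik.

| $n$ | 1 | 2 | 5 | 6 | 9 | 10 | 13 | 14 | 17 | 18 |
|---|---|---|---|---|---|---|---|---|---|---|
| $k$ | 0, 1 | 0, 1, 2 | 0, 5, possibly 40 | 0, 5, 6 | 0, 9 | 0, 9, 10 | 0, 13 | 0, 14 | 0, 17 | 0, 17, 18 |

The case $n=5$ shows why a bound on the field is not enough. The Fibonacci numbers $\ell=1,3,8,21,55,144,\dots$ all give $c=5$, and infinitely many of them are even. Among all $\ell\ge2$, Theorem 1.2 leaves only $\ell=8$, which we do not decide.

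## 4 Integrality and proof of Theorem 1.4

Here $\mathcal C$ is any spherical fusion category. The argument is modelled on the classical use of Adams operations in character rings. The congruence in 4.1 extends the one behind the Cauchy theorem of [BNRW].

Fix a prime $p$, and let $\mathcal O$ be the localization of $\mathbb Z[\zeta_L]$ at a prime $\mathfrak p$ above $p$. Choose a power $q>1$ of $|\mathcal O/\mathfrak p|$ that is divisible by $L_p$. Then $q\equiv1\pmod{L_{p'}}$, so $T^q=T_{p'}$. For $v\in K$ define
$$\Psi(v)=TST^q\lambda_vT^{-q}S^{-1}\mathbf 1 .$$

**4.1 Lemma** *If $v$ has coefficients in $\mathcal O$, then $\Psi(v)\equiv v^q\pmod{\mathfrak p}$.*

**Proof** The ring $K$ is commutative, so $v\mapsto v^q$ is $\mathcal O$-linear modulo $\mathfrak p$. It therefore suffices to treat a simple object $V$.

Apply (M3) to the spherical category $\mathcal Z$, whose center is $\mathcal Z\boxtimes\mathcal Z^{\rm rev}$:
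$$\nu_q^{X\boxtimes\mathbf 1}(V)=\sum_{Y,Y'}S_{XY}\,\theta_Y^q\,(YY')_V\,\theta_{Y'}^{-q}S_{\mathbf 1Y'}=\theta_X^{-1}\Psi(V)_X .$$
Thus $\Psi(V)_X$ is the trace of an operator on $\hom_{\mathcal Z}(X,V^{\otimes q})$ whose $q$-th power is $\theta_X^{q-1}$. The eigenvalues of this operator are roots of unity of $p$-power order. Its trace is therefore congruent to the dimension of the space, which is $(V^q)_X$. ∎

### 4.2 Proof of Theorem 1.4

We must show that $\Gamma_{p'}$ has entries in $\mathcal O$. Write $U_{p'}=\lambda_\tau$. It suffices to show that $\tau$ has coefficients in $\mathcal O$.

Suppose not. Let $\varpi$ generate $\mathfrak p$, and choose $i\ge1$ so that $v=\varpi^i\tau$ has coefficients in $\mathcal O$ and $v\not\equiv0\pmod{\mathfrak p}$.

By (1), $ST^q=S_pT_{p'}^{-1}U_{p'}^{-1}$. The operator $\lambda_v=\varpi^iU_{p'}$ commutes with $S_p$ and with $U_{p'}$. Hence
$$\Psi(v)=TT_{p'}^{-1}\lambda_vT_{p'}\mathbf 1=T_pv\equiv v\pmod{\mathfrak p}.$$
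By 4.1, $v\equiv v^q$. But $\tau$ has finite order, so $v$ is nilpotent modulo $\mathfrak p$. This forces $v\equiv0$, a contradiction. ∎

## 5 Unit fractions and proof of Theorem 1.1

Theorem 1.4 yields linear relations, with coefficients of controlled size, among the unit fractions $a_Y/f$ and the numbers $\ell_g/f$. When $\ell$ is large, $\ell/f$ is very close to the irrational number $\sqrt c/n$. A short sum of unit fractions cannot approximate it so well. We make this precise with a gap argument in the spirit of Landau's bound for groups with a given number of conjugacy classes.

**5.1 Intermediate Theorem** *Let $b$ be the largest power of $2$ dividing $n^2M$, and put $r=3nb^2$. Suppose that*
$$M>(4rnc)^{(3r)^{r+1}} .$$
*Then there is a set $G_\infty$ with $H\subseteq G_\infty\subseteq G$ such that $U_2$ fixes $\Sigma=\sum_{g\in G_\infty}w_g$.*

**Proof** Let $P=1-L_2^{-1}\sum_{j=1}^{L_2}U_2^j$. This is the orthogonal projection whose kernel is the fixed space of $U_2$. It is rational by (M2), and integral at odd primes by 1.4.

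The matrix $SPS^{-1}$ is diagonal with entries $0$ and $1$, so $D^2P$ is integral by (2). Since $D^2=n^2MQ$, the matrix $bP$ has integer entries. Also $PSw=0$, because $USw=STw=Sw$.

For each $g\in G$, write
$$v=bPw_g=\sum_{h\in G}v_hw_h+\sum_{Y\text{ cuspidal}}v_YY .$$
The coefficients are integers and $\|v\|^2\le2b^2$, so the sum of their absolute values is at most $2b^2$. Put $x_h=n\ell_h/f$ and $f_Y=f/a_Y\in\mathbb Z$. By (4), the equation $(v,Sw)=0$ reads
$$\sum_hv_hx_h=n\sum_Y\frac{v_Y}{f_Y}.\tag{6}$$
By 2.4, the denominator of $x_h$ divides $M_h$, and $|\sqrt c-x_h|\le4\sqrt c/M_h$.

Consider all the integers $M_h$, together with the $f_Y$ for those $Y$ that occur in one of these $n$ vectors $v$. There are at most $r$ of them. Put $y_j=(4rnc)^{(3r)^j}$. One of the $r+1$ intervals $(y_j,y_{j+1}]$, $0\le j\le r$, contains none of these integers. Call it $(y,y^{3r}]$, and set
$$G_\infty=\{h:M_h>y\}.$$
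This set contains $H$, because $M_h=M$ for $h\in H$.

Fix one of the vectors $v$ and let $z=\sum_{h\in G_\infty}v_h$. In (6), separate the terms with $M_h\le y$ or $f_Y\le y$ from the others. This gives
$$z\sqrt c=\frac st+\eta,\qquad s,t\in\mathbb Z,\quad1\le t\le y^r,\quad|\eta|\le\frac{4rnc}{y^{3r}}\le y^{1-3r}.$$
Consequently
$$|cz^2t^2-s^2|=t^2\,|\eta|\,|2z\sqrt c-\eta|\le y^{2r}\,y^{1-3r}\,y<1 .$$
The left side is an integer and $c$ is not a square, so $z=0$.

We have shown that $(Pw_g,\Sigma)=0$ for every $g$. Summing over $G_\infty$ gives $\|P\Sigma\|^2=0$, as required. ∎

Let $\varepsilon>1$ generate the positive units of norm $1$ in $\mathbb Q(\sqrt c)$. The reason for working with the prime $2$ is that $b$ stays bounded along the solutions of a Pell equation.

**5.2 Lemma** *The numbers $\log c$, $\log\varepsilon$ and $\log b$ are $O(n^2)$, with effective absolute constants.*

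**Proof** We first prove a weak form of the conductor bound of [SWY]. By (1) and (4),
$$(Sw,TSw)=(w,Sw)=-2\ell/\sqrt N .$$
So $-\ell/\sqrt N$ is a convex combination of roots of unity, with the rational weights $(Sw)_X^2/2$.

Apply the average of the operators $\chi(a)\sigma_a$, which fixes $-\ell/\sqrt N$. Let $\mathfrak d$ be the discriminant of $\mathbb Q(\sqrt c)$. By the standard evaluation of Gauss sums, the average kills a root of unity of order $s$ unless $\mathfrak d\mid s$. In that case the result has modulus at most $\sqrt{\mathfrak d}/\varphi(s)\le\sqrt{\mathfrak d}/\varphi(\mathfrak d)$. Hence
$$\varphi(\mathfrak d)^2/\mathfrak d\le N/\ell^2\le5n^2 ,$$
and so $\mathfrak d=O(n^3)$. The class number formula now gives $\log\varepsilon=O(\sqrt{\mathfrak d}\log\mathfrak d)=O(n^2)$.

To bound $b$, write $Q=\varepsilon^j$ with $j=2^ij'$ and $j'$ odd. Let $\operatorname{val}$ be a valuation above $2$ with $\operatorname{val}(2)=1$. The residue field has $2$ or $4$ elements, so $\eta=\varepsilon^3$ reduces to $1$. Therefore
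$$\operatorname{val}(M)=2\operatorname{val}(Q+1)\le2\operatorname{val}(\eta^j+1)=2\operatorname{val}(\eta^{2^i}+1).$$
If $i\ge2$ the right side equals $2$, since $\operatorname{val}(\eta^4-1)\ge2$. If $i\le1$ it is the valuation of the positive integer $\eta^{2^i}+2+\eta^{-2^i}\le4\varepsilon^6$. Thus $b\le4n^2\varepsilon^6$. ∎

### 5.3 Proof of Theorem 1.1

We may assume $k\ge n$, so that $k=\ell n<M$. Suppose that $M>\exp\exp\exp(Cn^2)$. If $C$ is large enough, 5.2 shows that the hypothesis of 5.1 holds. It also shows that $Q=\varepsilon^j$ with $j>25n^6$.

Every Lehmer number of index greater than $30$ has a primitive prime divisor [BHV]. Apply this to the pair $(\varepsilon^{1/2},\varepsilon^{-1/2})$ and the index $2j$. We obtain a prime $p$ such that $\varepsilon$ has order exactly $2j$ modulo each prime above $p$.

Then $2j\mid p^2-1$, so $p>5n^3$. We have $Q\equiv-1$, so $p\mid M$. For $g\notin H$, Lemma 2.4 gives $Q_g=\varepsilon^i$ with $0\le i<j$, so $p\nmid M_g$. The conclusion of 5.1 now contradicts Theorem 6.1 below. ∎

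## 6 Reduction modulo a primitive prime

**6.1 Theorem** *Let $p>5n^3$ be a prime that divides $M$ but divides no $M_g$ with $g\notin H$. If $H\subseteq G_\infty\subseteq G$, then $U_2$ does not fix $\Sigma=\sum_{g\in G_\infty}w_g$.*

Assume throughout this section that $U_2\Sigma=\Sigma$. We will compute the action of $\Gamma_2$ on certain invertible objects modulo $p$, and compare the result with the second indicators of $m$.

Fix a prime $\mathfrak p$ of $\overline{\mathbb Q}$ above $p$, with valuation ring $\mathcal O$. All congruences are modulo $\mathfrak p$. From $p\mid M$ we get
$$Q\equiv-1,\qquad D\equiv0,\qquad\ell d\equiv-2 .$$

### 6.2 Notation for Gauss sums

Let $\mathcal A$ be a finite abelian group with a nondegenerate quadratic form $\theta$, and let $\beta(x,y)=\theta_{xy}/\theta_x\theta_y$. For $h\in\mathcal A$ put
$$\mathfrak g(\mathcal A,h)=|\mathcal A|^{-1/2}\sum_{x\in\mathcal A}\theta_x^2\,\beta(x,h)^{-1}.$$
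Expanding the square gives $|\mathfrak g(\mathcal A,h)|^2=\sum_{x\in\mathcal A[2]}\theta_x^2\beta(x,h)^{-1}$. This is a character sum over the 2-torsion subgroup, so
$$|\mathfrak g(\mathcal A,h)|^2\in\{0,\,|\mathcal A[2]|\}.\tag{7}$$
By Fourier inversion, the nonzero value occurs for some $h$.

### 6.3 An equivalence relation

For $h\in H$, write $\lambda_h$ for multiplication by $A_h$, and put $\hat\lambda_h=S\lambda_hS^{-1}=\operatorname{diag}(A_h(Y))$. The balancing equation and its conjugate by $S$ are
$$T\lambda_hT^{-1}=\theta_h\lambda_h\hat\lambda_h^{-1},\qquad U\hat\lambda_hU^{-1}=\theta_h\hat\lambda_h\lambda_h .\tag{8}$$

Let $H_2$ be the Sylow 2-subgroup of $H$. For $h\in H_2$, tensoring by $A_h$ changes twists only by roots of unity of 2-power order. So $\lambda_h$ commutes with $T_{2'}$. It also commutes with $U_{2'}$, and hence with all of $\Gamma_{2'}$. In the same way, $\lambda_h$ commutes with $\Gamma_2$ when $h$ has odd order.

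Let $\mathcal G$ be the group generated by $\Gamma_2$ and the $\lambda_h$ with $h\in H_2$. It is normalized by $S$, and by 1.4 it has entries in $\mathcal O$. For vectors with coefficients in $\mathcal O$, write
$$v\sim v'\quad\text{if}\quad\dim(\gamma v)\equiv\dim(\gamma v')\ \text{ for all }\gamma\in\mathcal G .$$
This relation is $\mathcal O$-linear and $\mathcal G$-invariant.

**6.4 Lemma** *The vector $\Sigma_0=\sum_{h\in H_2}A_h$ satisfies $U_2\Sigma_0\sim\Sigma_0$.*

**Proof** If $DSv\equiv0$ then $v\sim0$, because $\dim(\gamma v)=(S\gamma S^{-1}\cdot DSv)_{\mathbf 1}$.

This applies to $v=A_g+B_g$ for every $g$, since $nSv$ is integral by (M4). For $g\notin H$ it also applies to $A_g$ and $B_g$ separately. Indeed, their dimensions $D/(n(1+Q_g^{\pm1}))$ are $\equiv0$, and we may use (2).

Hence $\Sigma\sim2\sum_{h\in H}A_h$. For $h$ of odd order we have $\lambda_hv\sim v$, since $\lambda_h$ commutes with $\mathcal G$. So $\Sigma\sim2[H:H_2]\,\Sigma_0$, and the scalar is a unit of $\mathcal O$. ∎

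Let $R$ be the radical of $\beta$ on $H_2$, and put $\bar H=H_2/R$. For $h\in H_2$, write $[h]=\sum_{x\in R}A_{hx}$.

**6.5 Proposition** *The twist is trivial on $R$, so it defines a nondegenerate quadratic form on $\bar H$. There is an eighth root of unity $\xi$, independent of $\mathfrak p$, such that for all $h\in H_2$*
$$\dim(T_2^2S_2[h])\equiv\xi\,|R|\,\mathfrak g(\bar H,h).$$

**Proof** Let $h\in H_2$. Since $\hat\lambda_h$ commutes with $\Gamma_{2'}$, the second equation of (8) holds with $U_2$ in place of $U$. With 6.4 this gives
$$U_2\hat\lambda_h\Sigma_0\sim\theta_h\hat\lambda_h\Sigma_0,\qquad\text{where }\ \hat\lambda_h\Sigma_0=\sum_{x\in H_2}\beta(h,x)^{-1}A_x .\tag{9}$$
For $h\in R$ we have $\hat\lambda_h\Sigma_0=\Sigma_0$ and $\theta_h=\pm1$. Taking dimensions in (9) shows that $\theta_h=1$.

Let $\bar S$, $\bar T$ and $\bar U=\bar S\bar T\bar S^{-1}$ be the modular matrices of $\bar H$, acting on the $\mathcal O$-span of the $[h]$. Thus $\bar S[h]=|\bar H|^{-1/2}\hat\lambda_h\Sigma_0$. For $v$ in this span we have $T_2v=\bar Tv$, and (9) says that $U_2v\sim\bar Uv$.

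Now $\bar T\bar U\bar T=\xi^{-1}\bar S^{-1}$, where $\xi^{-1}$ is the normalized Gauss sum of $\bar H$, an eighth root of unity. Comparison with (1) gives $S_2v\sim\xi\bar Sv$. Take $v=[h]$, apply $T_2^2$, and take dimensions. ∎

View $H_2$ inside $\mathcal A_0$, and put $\mathcal A=R^\perp/R$. This group has order $n^2/|R|^2$, carries a nondegenerate quadratic form, and contains $\bar H$.

**6.6 Proposition** *The group $R$ is the Sylow 2-subgroup of $G$, and $|D\,(U^2\mathbf 1,[e])|=|R|$.*

**Proof** Apply $ST^2$ to (3). By (M3) and (M4), for $h\in H_2$,
$$D\,(U^2\mathbf 1,A_h)=\mathfrak g(\mathcal A_0,h)+d\,\nu_2^{A_h}(m).$$
Summing over the coset $hR$ restricts the Gauss sum to $R^\perp$, and gives
$$D\,(U^2\mathbf 1,[h])=|R|\,\mathfrak g(\mathcal A,h)+d\,z_h,\qquad z_h:=\sum_{x\in R}\nu_2^{A_{hx}}(m).\tag{10}$$

We have $DSB\equiv-DS\mathbf 1$. So 2.5 shows that the left side of (10) is congruent to $\pm\dim(T_2^2S_2[h])$, with a sign independent of $\mathfrak p$. Put
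$$x_h=|R|\bigl(\mathfrak g(\mathcal A,h)\mp\xi\,\mathfrak g(\bar H,h)\bigr).$$
By 6.5 we have $x_h+dz_h\equiv0$, that is,
$$\ell x_h\equiv2z_h .\tag{11}$$

We claim that $x_h=z_h=0$. Both numbers lie in $\mathbb Z[\zeta]$ for a root of unity $\zeta$ of sufficiently large 2-power order. For $z_h$ this follows from (M3), since each $\hom(hx,m\otimes m)$ is one-dimensional. The two Gauss sums lie in $\mathbb Z[\zeta,\frac12]$, because the odd part of $\mathcal A$ contributes only a fourth root of unity. They are integral by (7), as $\mathbb Q(\zeta)$ has a single prime above $2$.

All conjugates of $x_h$ have modulus at most $2n$, and all conjugates of $z_h$ have modulus at most $n$. The same bounds hold for their coordinates in the power basis of $\mathbb Z[\zeta]$.

Congruence (11) holds for every $\mathfrak p$ above $p$, and $p$ is unramified in $\mathbb Q(\zeta)$. So corresponding coordinates $x,z\in\mathbb Z$ satisfy $\ell x\equiv2z\pmod p$. Since $n\ell^2\equiv-4\pmod p$, we get $p\mid x^2+nz^2$. But $x^2+nz^2\le5n^3<p$. This proves the claim.

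Choose $h$ with $\mathfrak g(\bar H,h)\ne0$. Then $x_h=0$ and (7) give $|\mathcal A[2]|=|\bar H[2]|$. The subgroup $\bar H$ is nondegenerate, so it is an orthogonal direct factor of $\mathcal A$. Its complement must therefore have odd order.

Let $G_2$ be the Sylow 2-subgroup of $G$. Comparing the 2-parts of $|\mathcal A|$ and $|\bar H|$ gives $|G_2|^2=|H_2||R|$, so $R=G_2$. In particular $\mathcal A$ has odd order, and $|\mathfrak g(\mathcal A,e)|=1$. The last assertion follows from (10). ∎

### 6.7 Proof of Theorem 6.1

The objects $A_x$ with $x\in R$ generate a Tannakian subcategory of $\mathcal Z$ that embeds in $\mathcal C$. By [ENO2, Proposition 2.10], $\mathcal C$ is the $\widehat R$-equivariantization of a fusion category $\mathcal C_R$ of dimension $D/|R|$. The center of $\mathcal C_R$ is the category of local modules over the algebra $\bigoplus_{x\in R}A_x$. Applying (M4) to this algebra and (M3) to $\mathcal C_R$, we get
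$$D\,(U^2\mathbf 1,[e])=|R|\sum_{V\in\mathcal C_R\text{ simple}}\dim(V)\,\nu_2(V).\tag{12}$$

The simple objects of $\mathcal C_R$ are the invertible ones, which form the group $G/R$ of odd order, and the summands $m_1,\dots,m_s$ of the image of $m$. The $m_i$ form a single $\widehat R$-orbit. So $s$ is a power of $2$, and the $m_i$ have a common irrational dimension $d_1$.

Suppose that $s>1$. Then $G/R$ cannot act transitively on the $m_i$, so some $m_i\otimes m_j^*$ has no invertible summand. This makes $d_1^2$ an integer multiple of $d_1$, which is impossible.

Hence $s=1$, and $m_1$ is self-dual. The sum in (12) is then $1\pm d_1$, a real irrational number. By 6.6 it has modulus $1$. This contradiction proves Theorem 6.1, and completes the proof of Theorem 1.1. ∎

## 7 Orders not divisible by 4: nonexistence results

When $N$ is divisible only by a small power of $2$, Theorem 1.4 almost determines the vector $u=S_2w$. We test the possibilities against the first two indicators of $m$, which are also the source of the bounds in [O2] and [L].

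We have $u\in E$ and $\|u\|^2=2$. Write $u=\sum_gu_gw_g+\sum_Yu_YY$, with $Y$ cuspidal, and put
$$\Phi(s)=\tfrac12\sqrt N\,(Sw,T^su)=\sum_Yu_Ya_Y\theta_Y^s-\sum_gu_g\ell_g\theta_g^s .$$
Define $\delta\in\{\pm1,\pm2\}$ by the condition $c/\delta\equiv1\pmod4$.

**7.1 Lemma**

(a) *The vector $u/\sqrt\delta$ is rational, and is integral at odd primes.*

(b) *The vector $\frac12\sqrt N\,u+\frac12n\ell\,S_2(\mathbf 1+B)$ is integral at $2$. If $\ell$ is even, so is $\frac12\sqrt N\,u$.*

(c) *We have $\sum_X|u_X|^2\theta_X=2\bar u_e$, where $X$ runs over all simple objects. Some $X$ with $u_X\ne0$ has $\theta_X=1$.*

(d) *We have $\Phi(1)=-\ell$ and $\Phi(2)=\pm(\ell\,|G[2]|-2\nu)$.*

**Proof** (a) By (M2) and (5), $\sigma_a(u)=\chi(a_2)u$, where $a_2\equiv a\pmod{L_2}$ and $a_2\equiv1\pmod{L_{2'}}$. This sign equals $\sigma_a(\sqrt\delta)/\sqrt\delta$. Integrality follows from 1.4.

(b) By (4), the first vector is $S_{2'}^{-1}I(m)$. Also $nS_2(\mathbf 1+B)=S_{2'}^{-1}\sum_gI(g)$. Both are integral at $2$ by 1.4.

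(c) Since $T_{2'}u=u$, the sum equals $(w,U_2w)$. By (1) this is $(w,S_2^{-1}w)=2\bar u_e$. The vector $Sw=S_{2'}u$ has a nonzero $T_2$-fixed component, because its coefficient at $\mathbf 1$ is nonzero. Hence so does $u$.

(d) By (1), $(Sw,Tu)=(w,S_{2'}S_2T_2S_2w)=(w,Sw)=-2\ell/\sqrt N$. By 2.5 and (5), $(Sw,T^2u)=\pm(U^2w,w)$. Finally (M3), (M4) and (4) give
$$\nu=(ST^2I(m))_{\mathbf 1}=\tfrac14\sqrt N\,(U^2w,w)+\tfrac12\ell\,|G[2]| .$$
Here we used that $U^2w\in E$ and that $\mathfrak g(\mathcal A_0,e)=|G[2]|$. ∎

### 7.2 Proof of Theorem 1.2

Let $\ell\ge2$. The four cases below cover all pairs $(n,\ell)$ with $4\nmid n$, except those allowed by 1.2(iii).

**Case I** *$n$ and $\ell$ are odd.* This case is already excluded in [SWY]. Here $N$ is odd and $S_2(\mathbf 1+B)=\mathbf 1+B$. By (a) and (b), $u/\sqrt\delta$ is an integer vector and $u_e\ne0$. So $u$ is a multiple of $w$, and $\Phi(1)=\Phi(2)$. Then (d) gives $\ell=|\ell-2\nu|$, a contradiction.

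**Case II** *$n\equiv2\pmod4$ and $\ell$ is even, or $n\equiv1$ and $\ell\equiv2\pmod4$.* Here $N$ is $8$ times an odd number, and $\delta=\pm2$. By (a) and (b), $z=\sqrt\delta\,u$ is an integer vector with $\|z\|^2=4$. In particular $|z_{\mathbf 1}|\le1$. List each twist $\theta_X$ with multiplicity $z_X^2$. By (c), we obtain four roots of unity with sum $\pm2z_{\mathbf 1}\sqrt\delta$.

Suppose that $z_{\mathbf 1}\ne0$. Then two of these roots are $\theta_{\mathbf 1}=\theta_B=1$, so $-2\pm2\sqrt\delta$ is a sum of two roots of unity. This is impossible, since it has a conjugate of modulus greater than $2$.

So the four roots have sum zero, and they form two opposite pairs. By (c) they are $\pm1,\pm\omega$ for some $\omega$. Now $\Phi(1)=-\ell$ gives $\sqrt\delta\in\mathbb Q+\mathbb Q\omega$. This is impossible too, since $\mathbb Q(\sqrt{\pm2})$ contains no irrational root of unity.

**Case III** *$n\equiv2\pmod4$ and $\ell$ is odd.* Here $N/4\equiv3\pmod4$, so $\delta=-1$. Let $g$ be the involution of $G$. By (M4),
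$$S_2(\mathbf 1+B)=\tfrac12\sum_\alpha J(\alpha),$$
where $\alpha$ runs over the four elements of 2-power order in $\mathcal A_0$.

By (a) and (b), we have $u_e/i\in\frac12+\mathbb Z$ and $u_g/i\in\frac12\mathbb Z$, and all other $u_h/i$ and $u_Y/i$ are integers. Since $\|u\|^2=2$, this forces
$$u=i\left(\pm\tfrac12w\pm\tfrac12w_g\pm Y\right)$$
for a single cuspidal $Y$.

We know that $\theta_g=\pm1$, and (c) reads $\frac12+\frac12\theta_g+\theta_Y=\pm i$. Hence $\theta_g=-1$ and $\theta_Y=\pm i$, so $\Phi(2)\in i\mathbb Q$. By (d), $2\ell-2\nu=0$, a contradiction. Together with Case II, this proves (i).

**Case IV** *$n$ is odd and $4\mid\ell$.* Here $N/4\equiv n\pmod4$, so $\delta=\pm1$ and $\delta\equiv n\pmod 4$. By (a) and (b), $u/\sqrt\delta$ is an integer vector in $E$ of squared norm $2$.

If this vector were $\pm w_g$, then (c) would give $g=e$, and we would reach the contradiction of Case I. So $u=\sqrt\delta\,(\pm Y\pm Y')$ for two distinct cuspidal objects. By (c), their twists are $1$ and $-1$ in some order.

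The equation $\Phi(1)=-\ell$ now forces $\delta=1$, that is, $n\equiv1\pmod4$. Together with Case I, this proves (iii). Moreover, (d) gives
$$\{a_Y+a_{Y'},\ |a_Y-a_{Y'}|\}=\{\ell,\ \ell-2\nu\}.$$
We may therefore assume that $a_{Y'}=1$ and $a_Y=y:=\ell-\nu$. In particular $y^2\mid N=nM$.

Next we show that $y\mid M$. We have $Y=\pm\frac12(u\pm Tu)$. Also $S_2u=\pm w$ by (5), since $S_2^2$ is one of the matrices $\Delta_a$, and $S_2Tu=Tu$ by (1). So $S_2Y$ is $\pm\frac12w$ plus a combination of cuspidal objects.

By (2) and 1.4, the vector $(\sqrt N/y)\,SS_2Y$ is integral at odd primes. Multiply it in $K$ by $\mathbf 1+B$. The values of $\mathbf 1+B$ at $\mathbf 1$, at $B$ and at cuspidal objects are $1+Q$, $1+Q^{-1}$ and $0$. So the product is
$$\pm\frac{\sqrt N}{2y}\Bigl((1+Q)\,S\mathbf 1-(1+Q^{-1})\,SB\Bigr).$$
Since $S_{\mathbf 1Y'}=-S_{BY'}=1/\sqrt N$, its coefficient at $Y'$ is $\pm M/2y$. As $y$ is odd, $y\mid M$. The integers $n$ and $M$ are coprime, so $y^2\mid M$.

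It remains to deduce the bound in (ii). We have $M=ny^2+2n\nu y+n+4$. So $n+4=jy$ for an odd integer $j$, and $y$ divides the nonzero integer $j-8\nu$.

If $\nu=-1$, then $y\le j+8$. Hence $y(y-8)\le n+4$, and $\ell=y-1\le3+\sqrt{n+20}$.

If $\nu=1$, then either $y(y+8)\le n+4$, or $y\in\{3,7\}$ and $n\ge5$. In both cases $\ell=y+1$ satisfies the same bound. ∎

## References

[BHV] **Yu Bilu, G Hanrot, P Voutier**, *Existence of primitive divisors of Lucas and Lehmer numbers*, J. Reine Angew. Math. 539 (2001)

[BJT] **D Barter, C Jones, H Tucker**, *Eigenvalues of rotations and braids in spherical fusion categories*, arXiv:1611.00071

[BNRW] **P Bruillard, S-H Ng, E Rowell, Z Wang**, *Rank-finiteness for modular categories*, J. Amer. Math. Soc. 29 (2016)

[DLN] **C Dong, X Lin, S-H Ng**, *Congruence property in conformal field theory*, Algebra Number Theory 9 (2015)

[DMNO] **A Davydov, M Müger, D Nikshych, V Ostrik**, *The Witt group of non-degenerate braided fusion categories*, J. Reine Angew. Math. 677 (2013)

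[EG] **D Evans, T Gannon**, *Near-group fusion categories and their doubles*, Adv. Math. 255 (2014)

[ENO1] **P Etingof, D Nikshych, V Ostrik**, *On fusion categories*, Ann. of Math. 162 (2005)

[ENO2] **P Etingof, D Nikshych, V Ostrik**, *Weakly group-theoretical and solvable fusion categories*, Adv. Math. 226 (2011)

[I] **M Izumi**, *A Cuntz algebra approach to the classification of near-group categories*, arXiv:1512.04288

[KO] **A Kirillov Jr, V Ostrik**, *On a $q$-analogue of the McKay correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field theories*, Adv. Math. 171 (2002)

[L] **H Larson**, *Pseudo-unitary non-self-dual fusion categories of rank 4*, J. Algebra 415 (2014)

[MY] **Y Meng, Z Yu**, *The multiplicity bound for near-group fusion categories of type $\mathbb Z/4\mathbb Z+k$*, arXiv:2611.12191

[NS] **S-H Ng, P Schauenburg**, *Congruence subgroups and generalized Frobenius–Schur indicators*, Comm. Math. Phys. 300 (2010)

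[O1] **V Ostrik**, *Fusion categories of rank 2*, Math. Res. Lett. 10 (2003)

[O2] **V Ostrik**, *Pivotal fusion categories of rank 3* (with an appendix written jointly with D Nikshych), Mosc. Math. J. 15 (2015)

[RW] **D Radchenko, C Wheeler**, *Real quadratic fields and finite quantum dilogarithms I*, arXiv:2609.21892

[S1] **A Schopieray**, *Categorification of integral group rings extended by one dimension*, arXiv:2208.07319

[S2] **A Schopieray**, *On modular data of Lie type*, arXiv:2612.51131

[Si] **J Siehler**, *Near-group categories*, Algebr. Geom. Topol. 3 (2003)

[SWY] **A Schopieray, Y Wang, Z Yu**, *Stretched near-groups*, arXiv:2611.11240

[TY] **D Tambara, S Yamagami**, *Tensor categories with fusion rules of self-duality for finite abelian groups*, J. Algebra 209 (1998)
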